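\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\a{\alpha}
\def\e{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{On totally real pencils and real discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many singular members of a real pencil of hypersurfaces can be real. We prove that all of them can, in every large multiple of an ample class on a smooth projective toric variety and in every ample class on a product of projective spaces. In other words, the corresponding $A$-discriminants, and all hyperdeterminants, have only real and simple roots on some real line. The pencil can be defined by real base points, and pencils with only real singular members also exist on complete intersections in these varieties.
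\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This article deals with the real points of discriminants. The degree of the discriminant of a linear system is the number of singular members of a general pencil. If the pencil is real, these members may come in conjugate pairs, and we ask whether they can all be real.

Tropical geometry gives a good description of discriminants over the complex numbers \cite{DFS}, \cite{DT}. Tabera \cite{Tabera} added signs to this description and determined the singular points of a real tropical hypersurface; see also \cite{Jurgens}. These results decide whether one signed tropical singularity has a real lift. To count real singular hypersurfaces, one has to control all the singular members of a single pencil at once.

The counting problem was posed by Markwig, Markwig and Shustin \cite{MMS} for surfaces in $\PP^3$ and by Sinichkin \cite[Question 1.1]{Sinichkin} in $\PP^n$, where the complex count in degree $d$ is $(n+1)(d-1)^n$. For plane curves this number is attained over the reals \cite[Lemma 2.1]{MMSS}. For $n\geq 3$ these papers give lower bounds, such as $\frac32d^3+O(d^2)$ for surfaces \cite{MMS} and $2(d-1)^n$ for pencils in any dimension \cite[Lemma 2.2]{MMSS}. A lower bound for other three-dimensional Newton polytopes also appears in \cite{MMS}. For a random pencil the real count has only order $d^{n/2}$ \cite{Ancona}.

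We show that the real count can be exactly the complex one for every smooth lattice polytope, of any dimension, once it is dilated by a large enough integer (Theorem~\ref{thm:toric}). For products of projective spaces there is no condition on the multidegree (Theorem~\ref{thm:products}). This includes the hyperdeterminants of all formats, and the case of one factor answers the two questions above. In both settings the pencil can be defined by real point conditions. Both theorems also produce real complete intersections that carry a Lefschetz pencil with only real critical points. We do not settle the problem for singular toric varieties or for arbitrary real varieties.

Patchworking alone does not give these results. A unimodular simplex contributes a real critical point only if a certain exponent vector avoids the hyperplanes spanned by its facets, and the exponents $1,-1$ of a pencil $f/g$ are far from generic. We therefore work with a larger class of problems, the critical points of products of powers of sections on complete intersections. This class is stable under the degeneration $h=th_0+zh_1$, where $z$ defines a smooth divisor. Our main observation is that these degenerations can be ordered so that certain partial sums of exponents stay positive. Then no critical point is lost, and no condition on signs ever appears. At the end only monomials remain, and we can make their exponents generic.

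The degeneration itself is the small perturbation of Harnack \cite{Harnack}, and the layers that it creates are related to the triangulations of Itenberg and Viro \cite{IV}. The last step uses Viro's method \cite{Viro} in the forms given by Sturmfels for complete intersections \cite{Sturmfels} and by Shustin for critical points \cite{Shustin}; compare also \cite{BLR}.

Section~\ref{sec:prelim} sets up the class of critical point problems. Section~\ref{sec:cuts} contains the degeneration and the positivity argument. We apply them to products of projective spaces in Section~\ref{sec:flags} and to toric varieties in Section~\ref{sec:toric}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a smooth, geometrically connected projective variety of dimension $n$ over $\R$. Line bundles, sections and linear equivalences are defined over $\R$. We write line bundles additively and use the same letter for their first Chern classes. Toric varieties carry their standard real structure.

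A pencil is a \textbf{Lefschetz pencil} if its base locus is cut out transversally and each singular member has just one singular point, which is an ordinary double point. These points are the \textbf{critical points} of the pencil. A general pencil in a very ample system is a Lefschetz pencil.

\begin{definition}
Let $L,N_1,\ldots,N_r$ be very ample line bundles on $X$, with $0\leq r<n$. The tuple $(L;N_1,\ldots,N_r)$ is \textbf{totally real} if there are sections of the $N_j$ that cut out a smooth variety $Y$ transversally, and two sections of $L$ that span a Lefschetz pencil on $Y$ all of whose critical points are real. If $r=0$, then $Y=X$ and we say that $L$ is totally real.
\end{definition}

Fix a finite family of smooth divisors $D_i=\{z_i=0\}$ on $X$ that is \textbf{transversal}, meaning that every subfamily intersects transversally. Fix also a finite set $B$ of \textbf{labels}, each with a line bundle $L_b$. A label stands for a section $h_b$ of $L_b$ that has not been chosen yet.

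\begin{definition}\label{def:system}
A \textbf{system} $\cP$ consists of
\begin{enumerate}
\item a set $J$ of indices such that $S=\bigcap_{i\in J}D_i$ is not empty,
\item a divisor $E=\sum_{i\notin J}s_iD_i$ with $s_i\in\Z$,
\item a subset $I\subseteq B$ and \textbf{exponents} $a_b\in\Z$ for $b\in I$, possibly zero,
\end{enumerate}
such that $E+\sum_{b\in I}a_bL_b\sim0$ on $X$.
\end{definition}

Let $S^\circ$ be the complement in $S$ of the $D_i$ with $s_i\neq0$, and put $\varphi=\prod_{i\notin J} z_i^{s_i}$. Consider the variety of tuples $(x,(\lambda_b)_{b\in I})$, where $x\in S^\circ$ and $\lambda_b$ is a nonzero linear form on the fiber of $L_b$ at $x$. On this variety $\varphi\prod\lambda_b^{-a_b}$ is an invertible function, well defined up to a constant factor.

\begin{definition}
Let $h=(h_b)_{b\in B}$ be a choice of sections. A \textbf{solution} of $\cP$ is a critical point of
\[\Psi=\sum_{b\in I}\lambda_bh_b+\log\Big(\varphi\prod_{b\in I}\lambda_b^{-a_b}\Big),\]
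that is, a zero of the algebraic form $d\Psi$. We write $R(\cP,h)$ for the number of nondegenerate real solutions.
\end{definition}

In local trivializations, the solutions are given by
\[\lambda_bh_b=a_b\quad(b\in I),\qquad \sum_{b\in I}\lambda_b\,dh_b+\frac{d\varphi}{\varphi}=0.\]
So the labels with $a_b=0$ are equations, and $x$ is a critical point of $\varphi\prod_{a_b\neq0}h_b^{a_b}$ on the subvariety of $S^\circ$ that they define, with nonzero Lagrange multipliers. If the equations are transversal at $x$, then $x$ determines $\lambda$, and the solution is nondegenerate exactly when the critical point is.

\begin{definition}
Put $\theta(L,a)=1/(1-L)$ if $a\neq0$ and $\theta(L,0)=L/(1-L)$. The \textbf{expected number} of solutions of $\cP$ is
\[\nu(\cP)=\int_S c(\Omega_S)\prod_{s_i\neq0}\frac1{1-D_i}\prod_{b\in I}\theta(L_b,a_b).\]
A finite set of systems is \textbf{solvable} if there is one choice of sections $h$ with $R(\cP,h)\geq\nu(\cP)$ for every system $\cP$ in the set.
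\end{definition}

This is the usual count by logarithmic Chern classes, cf.\ \cite{CHKS}. We do not assume that the $L_b$ are ample, so $\nu(\cP)$ is just an integer, of any sign. We will use the logarithmic Poincar\'e--Hopf formula
\begin{equation}\label{eq:PH}
\int_S c(\Omega_S)\prod_{s_i\neq0}\frac1{1-D_i}=(-1)^{\dim S}\chi(S^\circ(\C)).
\end{equation}

\begin{example}\label{ex:trivial}
Suppose that $L_b$ is trivial and $h_b=1$ for all $b\in I$. If some $a_b$ is zero, then $\nu(\cP)=0$. Otherwise $\nu(\cP)$ is the number \eqref{eq:PH}, and $R(\cP,h)$ is the number of nondegenerate real critical points of the function $\varphi$ on $S^\circ$.
\end{example}

We now write our problem in this language.

\begin{definition}\label{def:pencil}
Given $(L;N_1,\ldots,N_r)$, take the ordered set of labels
\[f'<f<e_1<\cdots<e_r<e'_1<\cdots<e'_{n-2}<g<g',\]
where $e_j$ has bundle $N_j$ and the others have bundle $L$. The two \textbf{pencil systems} have $S=X$, $E=0$ and the following labels and exponents:
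\begin{align*}
\cP_{\rm crit}&:\quad(f,1),\ (e_1,0),\ldots,(e_r,0),\ (g,-1),\\
\cP_{\rm base}&:\quad(f',1),\ (f,0),\ (e'_1,0),\ldots,(e'_{n-2},0),\ (g,0),\ (g',-1).
\end{align*}
If $n=1$ we omit $\cP_{\rm base}$.
\end{definition}

\begin{lemma}\label{lem:pencil}
Assume that the set of pencil systems is solvable. Then $(L;N_1,\ldots,N_r)$ is totally real. If moreover $r=0$ and $n\geq2$, there is a nonempty open set of configurations of $\dim|L|-1$ real points of $X$ such that the members of $|L|$ through them form a Lefschetz pencil with only real critical points.
\end{lemma}
\begin{proof}
We denote the sections by their labels. Nondegenerate real solutions survive a small real perturbation, so we may take the sections general. Then $Y=\{e_1=\cdots=e_r=0\}$ is smooth, and $f,g$ are smooth members of a Lefschetz pencil on $Y$. Computing the Euler characteristic of $Y-\{fg=0\}$ along the fibers of $f/g$ and using \eqref{eq:PH}, we find that the pencil has
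\[\int_Y\frac{c(\Omega_Y)}{(1-L)^2}=\nu(\cP_{\rm crit})\]
critical points. Distinct real solutions of $\cP_{\rm crit}$ give distinct real critical points. Hence all critical points are real.

Let now $r=0$, $n\geq2$ and $Z=\{f=g=0\}$. Since $\nu(\cP_{\rm base})=L^n$, the smooth variety $Z$ has at least $L^n$ real points. If $n=2$, these are all its points. If $n\geq3$, then $Z$ is connected. In both cases $Z(\R)$ is Zariski dense in $Z$. By the Koszul resolution and the vanishing of $H^1(X,-L)$, the members of $|L|$ that contain $Z$ are exactly those of the pencil. So some $\dim|L|-1$ points of $Z(\R)$ impose independent conditions and define the pencil. Nearby real configurations define nearby real pencils, and these have the same property.
\end{proof}

\section{Cutting Systems Along Divisors}\label{sec:cuts}

We first describe the effect of a single degeneration.

\begin{definition}\label{def:cut}
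Let $b$ be a label and $D=D_i$. The \textbf{cut} of $b$ along $D$ replaces $b$ by two labels $b^0,b^1$, with bundles $L_b$ and $L_b-D$. The \textbf{children} of a system $\cP$ are the following.
\begin{enumerate}
\item If $b\notin I$, the only child is $\cP$.
\item If $b\in I$ and $i\in J$, the only child is $\cP$ with $b$ replaced by $b^0$.
\item If $b\in I$ and $i\notin J$, write $a=a_b$ and $s=s_i$. In the \textbf{outer child}, $b$ is replaced by $b^1$ with exponent $a$, and $s_i$ becomes $s+a$. In the \textbf{inner child}, $i$ is added to $J$, the term $sD$ is removed from $E$, and $b$ is replaced by $b^0$ and $b^1$, with exponents $s+a$ and $-s$. The inner child is omitted if $S\cap D$ is empty.
\end{enumerate}
The cut is \textbf{regular} for $\cP$ unless we are in case (3) and $s+a=0$.
\end{definition}

The children satisfy the linear equivalence in Definition~\ref{def:system}. For the inner child this is the identity $(s+a)L_b-s(L_b-D)=aL_b+sD$.

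\begin{lemma}\label{lem:cut}
Suppose that a cut is regular for every system in a finite set. If the set of all their children is solvable, then so is the original set.
\end{lemma}
\begin{proof}
Take sections that work for the children, write $z=z_i$ and put
\[h_b=t\,h_{b^0}+z\,h_{b^1},\qquad 0<t\ll1.\]
In case (1) there is nothing to prove. In case (2) we have $h_b=th_{b^0}$ on $S$, and it is enough to rescale $\lambda_b$. Let $\cP$ be as in case (3).

We first lift the solutions of the children. Let $t=0$. Over $\{z\neq0\}$, the substitution $\lambda_{b^1}=z\lambda_b$ turns $\Psi$ into the function of the outer child. Since $s+a\neq0$, all solutions of the outer child lie over $\{z\neq0\}$. By the implicit function theorem, each nondegenerate real one gives a nondegenerate real solution of $\cP$ for small $t$.

Now take a nondegenerate real solution of the inner child. Near the corresponding point of $S\cap D$, choose real trivializations and real coordinates $(z,\xi)$ on $S$. Then $\varphi=z^s\varphi_1$, with $\varphi_1$ invertible. Replace the coordinates $z,\lambda_b$ by
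\[\lambda_{b^0}=t\lambda_b,\qquad\lambda_{b^1}=z\lambda_b.\]
Up to an additive constant, $\Psi$ becomes
\[\lambda_{b^0}h_{b^0}+\lambda_{b^1}h_{b^1}+\sum_{c\neq b}\lambda_ch_c+\log\Big(\varphi_1\,\lambda_{b^0}^{-s-a}\,\lambda_{b^1}^{s}\prod_{c\neq b}\lambda_c^{-a_c}\Big),\]
where the sections and $\varphi_1$ are evaluated at $(t\lambda_{b^1}/\lambda_{b^0},\xi)$. This expression is analytic in $t$, and for $t=0$ it is the function of the inner child. Again we get a nondegenerate real solution of $\cP$.

These solutions are distinct for small $t$. Indeed, those of the second kind tend to $D$ and those of the first kind do not, and each of them determines the solution it came from as a limit. So $R(\cP,h)$ is at least the sum of the numbers $R$ of the children.

It remains to see that $\nu(\cP)$ is the sum of the numbers $\nu$ of the children. Put
\[U=\frac1{1-L_b},\qquad V=\frac1{1-L_b+D},\qquad\text{so that }U-V=DUV.\]
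Let $\delta=1$ if $a=0$ and $\delta=0$ otherwise. Let $G$ be the integrand of $\nu(\cP)$ without the factors that belong to $D$ and $b$. By adjunction, $c(\Omega_{S\cap D})$ is the restriction of $c(\Omega_S)/(1-D)$. Since $s+a\neq0$, the sum for the children is
\[\int_S\frac{G}{1-D}\Big(V-\delta+DU\,\theta(L_b-D,-s)\Big).\]
If $s\neq0$, the bracket is $V-\delta+DUV=U-\delta$. If $s=0$, then $\delta=0$ and the bracket is $V+DU(V-1)=(1-D)U$. In both cases the integral is $\nu(\cP)$.
\end{proof}

No sign of any section enters this proof. The only thing to watch is regularity, and it cannot be dropped.

\begin{example}
Let $X=\PP^1$, let $D$ be a point, $E=-D$, and take one label of degree $1$ and exponent $1$. Then $\nu=0$. The cut along $D$ is not regular, and the two children have expected numbers $-2$ and $0$.
\end{example}

A long sequence of cuts creates many systems with exponents of both signs, and each label occurs in many of them. We need one sequence that is regular for all of them.

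\begin{definition}\label{def:schedule}
A \textbf{schedule} consists of
\begin{enumerate}
\item a list $D_{(1)},\ldots,D_{(M)}$ of divisors of our family, with repetitions allowed,
\item vectors $\psi_1,\ldots,\psi_M\in\N^M$, with $\psi_k$ supported on the indices larger than $k$,
\item a total order on $B$ and a \textbf{weight} $\a_b\in\N^M$ for each label.
\end{enumerate}
Here $0\in\N$. Let $\e_1,\ldots,\e_M$ be the standard basis, and let $\pi_k$ be the linear map that sends $\e_k$ to $\psi_k$ and fixes the other basis vectors. The schedule is run in \textbf{rounds} $k=1,\ldots,M$. In round $k$, as long as some label has $\a_{b,k}>0$, we cut the first such label along $D_{(k)}$. The new labels $b^0<b^1$ take its place in the order, with weights $\pi_k(\a_b)$ and $\a_b-\e_k$.
\end{definition}

Each cut in round $k$ lowers $\sum_b\a_{b,k}$ by one, so the process ends, and at the end all weights are zero. Taking children at every cut, we obtain the \textbf{descendants} of a system. We call them \textbf{final} after round $M$.

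Let us make round $k$ explicit. Write $D=D_{(k)}$ and $m_b=\a_{b,k}$, and let $\bar\a$ denote the vector $\a$ with its $k$-th coordinate set to zero. The label $b$ is replaced by labels $b_0<\cdots<b_{m_b}$, where $b_j$ has
\begin{equation}\label{eq:layers}
\text{bundle }L_b-jD\qquad\text{and weight }\bar\a_b+(m_b-j)\psi_k.
\end{equation}
A system $\cP$ present at the start of the round has descendants of three types at its end. If $D$ is one of the divisors indexed by $J$, there is only one:
\begin{itemize}
\item[(A)] Each $b\in I$ is replaced by $b_0$.
\end{itemize}
Otherwise, let $s$ be the coefficient of $D$ in $E$. Either we take the outer child every time, or we take the inner child at some cut and are in case (1) or (2) of Definition~\ref{def:cut} from then on:
\begin{itemize}
\item[(B)] Each $b\in I$ is replaced by $b_{m_b}$, and $s$ becomes $s+\sum_{b\in I}a_bm_b$.
\item[(C)] For $c\in I$ and $0\leq j<m_c$ there is a system on $S\cap D$, provided this set is not empty. Each $b<c$ is replaced by $b_{m_b}$ and each $b>c$ by $b_0$. The label $c$ is replaced by $c_j$ and $c_{j+1}$, with exponents $u+a_c$ and $-u$, where
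\[u=s+\sum_{b\in I,\ b<c}a_bm_b+ja_c.\]
\end{itemize}
The \textbf{total weight} $w=\sum_{b\in I}a_b\a_b$ changes by a rule that does not depend on $c$ or $j$:
\begin{equation}\label{eq:total}
\begin{aligned}
&\text{(A)}\quad w\mapsto\pi_k(w),\\
&\text{(B)}\quad w\mapsto\bar w,\quad s\mapsto s+w_k,\\
&\text{(C)}\quad w\mapsto\pi_k(w)+s\psi_k.
\end{aligned}
\end{equation}
The last line follows from
\begin{equation}\label{eq:pair}
(u+a_c)\a_{c_j}-u\,\a_{c_{j+1}}=a_c\bar\a_c+\Big(s+\sum_{b\in I,\ b\leq c}a_bm_b\Big)\psi_k.
\end{equation}

\begin{definition}\label{def:positive}
For $c\in I$ put $w^c=\sum_{b\in I,\,b\leq c}a_b\a_b$. The system $\cP$ is \textbf{positive} if
\begin{enumerate}
\item every divisor of the schedule has a nonnegative coefficient in $E$,
\item for every $c\in I$, the vector $w^c$ is nonnegative and its support contains the support of $\a_b$ for all $b\in I$ with $b\leq c$.
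\end{enumerate}
It is \textbf{negative} if it becomes positive when we change the signs of $E$ and of all the exponents.
\end{definition}

The following result is our main tool.

\begin{theorem}\label{thm:reduction}
Consider a schedule and a finite set of systems, each of them positive or negative. If the set of their final descendants is solvable, then so is the original set.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cut}, applied from the last cut to the first, it is enough to show that all cuts are regular. Taking children commutes with the change of signs, so we only have to deal with positive systems. Let $\cP$ be positive at the start of round $k$. We show that the cuts of this round are regular and that the descendants at its end are positive.

The numbers that must not vanish are the numbers $u+a_c$ in (C), for $c\in I$ and $0\leq j<m_c$. Put $w^{<c}=w^c-a_c\a_c$. This is the previous partial sum, or zero, so it is nonnegative. We have
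\[u+a_c=s+\frac{m_c-j-1}{m_c}\,w^{<c}_k+\frac{j+1}{m_c}\,w^c_k.\]
Since $m_c>0$, positivity gives $w^c_k>0$. Hence $u+a_c>0$.

Condition (1) is preserved, because in type (B) we add $w_k\geq0$ to $s$. We check condition (2). The maps $\pi_k$ and $\a\mapsto\bar\a$ have nonnegative matrices, so they preserve nonnegative vectors and inclusions between their supports. This settles types (A) and (B), and also the partial sums before $c_j$ in type (C).

The partial sum at $c_j$ is $\bar w^{<c}+(u+a_c)\a_{c_j}$, which has the required property because $u+a_c>0$. By \eqref{eq:pair}, the partial sum at $c_{j+1}$ is $\pi_k(w^c)+s\psi_k$, and for $b>c$ the partial sum at $b_0$ is $\pi_k(w^b)+s\psi_k$. These vectors are nonnegative. By \eqref{eq:layers}, every label that comes from $b'$ has weight at most $\pi_k(\a_{b'})$ in each coordinate. For $b'\leq b$ the support of this weight is therefore contained in that of $\pi_k(w^b)$.
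\end{proof}

\section{Flags and Hyperdeterminants}\label{sec:flags}

A \textbf{flag} of a line bundle $H$ is a list of sections of $H$ without common zeros. Let $z_{i,0},\ldots,z_{i,n_i}$ be a flag of $H_i$ for $1\leq i\leq p$, and assume that these sections define distinct members of our transversal family. A \textbf{flag schedule} lists these divisors in the lexicographic order of $(i,l)$ and has
\[\psi_{(i,l)}=\e_{(i,l+1)}\quad(l<n_i),\qquad\psi_{(i,n_i)}=0,\qquad\a_b=\sum_im_{b,i}\,\e_{(i,0)}\]
for some integers $m_{b,i}\geq0$.

\begin{lemma}\label{lem:flag}
Let $\cP$ be a system whose $J$ and $E$ do not involve the divisors of the flags, and put $\kappa_i=\sum_{b\in I}a_bm_{b,i}$. For each final descendant there are $0\leq l_i\leq n_i$ such that its variety and its divisor are
\[S\cap\{z_{i,l}=0\text{ for all }i\text{ and }l<l_i\}\qquad\text{and}\qquad E+\sum_i\kappa_i\{z_{i,l_i}=0\}.\]
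Its labels that come from $b$ have bundle $L_b-\sum_im_{b,i}H_i$.
\end{lemma}
\begin{proof}
Type (A) does not occur, since each divisor is used only once. The sections of the $i$-th flag have no common zero, so its rounds cannot all be of type (C). Let $(i,l_i)$ be the first one of type (B). By \eqref{eq:total}, the earlier rounds move the total weight $\kappa_i$ from $(i,0)$ to $(i,l_i)$, and this round adds it to the divisor. After that, the labels of the descendant have weight zero along this flag, and the remaining rounds of the flag do not change it.

By \eqref{eq:layers}, the class $L_b-\sum_k\a_{b,k}D_{(k)}$ is inherited by the new labels in type (B), and also in type (C) when $l<n_i$. The final weights are zero, which gives the last claim.
\end{proof}

With two flags for each bundle, we can pass from monomials to pencils on any variety.

\begin{proposition}\label{prop:twoflags}
For $1\leq i\leq p$, let $(x_{i,l})$ and $(y_{i,l})$ be two flags of $H_i$, whose divisors together form a transversal family. Let $L=\sum d_iH_i$ with all $d_i\geq1$, and let $N_1,\ldots,N_r$ be nonnegative integer combinations of the $H_i$. Suppose that, on every nonempty variety
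\[S=\{x_{i,l}=0\text{ for }l<l_i,\quad y_{i,l}=0\text{ for }l<l'_i,\quad1\leq i\leq p\},\]
the function $\prod_i(x_{i,l_i}/y_{i,l'_i})^{d_i}$ has at least $(-1)^{\dim S}\chi(S^\circ(\C))$ nondegenerate real critical points in the complement $S^\circ$ of its zeros and poles. Then the set of pencil systems is solvable.
\end{proposition}
\begin{proof}
First run the flag schedule of the $x_{i,l}$, with the order of Definition~\ref{def:pencil}. Give weight zero to $g$ and $g'$. For the other labels, let $m_{b,i}$ be the coefficient of $H_i$ in $L_b$. In both pencil systems every partial sum $w^c$ equals $\sum d_i\e_{(i,0)}$, so they are positive. The labels $g,g'$ are not cut and keep their exponents.

Then run the flag schedule of the $y_{i,l}$ on the resulting systems. This time take an order that starts with $g'<g$, put $m_{b,i}=d_i$ for these two labels, and give weight zero to the others. Every partial sum equals $-\sum d_i\e_{(i,0)}$, so all the systems are negative.

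By Lemma~\ref{lem:flag}, the labels that occur in the final systems have trivial bundles, and their $S$ and $\varphi$ are those of the statement. These systems are solvable by Example~\ref{ex:trivial}. We conclude by applying Theorem~\ref{thm:reduction} twice.
\end{proof}

\begin{theorem}\label{thm:products}
Let $X=\PP^{n_1}\times\cdots\times\PP^{n_p}$, and let $L,N_1,\ldots,N_r$ be any ample line bundles, with $r<n$. Then the set of pencil systems is solvable. In particular, $(L;N_1,\ldots,N_r)$ is totally real.
\end{theorem}
\begin{proof}
On the $i$-th factor take $2n_i+2$ real linear forms in general position, and split them into two flags. Each variety $S$ in Proposition~\ref{prop:twoflags} is a product of linear spaces. If one of them has dimension $q>0$, then $S^\circ(\C)$ has a factor $\C^*\times\C^{q-1}$ and its Euler characteristic is zero. Otherwise $S^\circ=S$ is one real point, and it is a nondegenerate critical point.
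\end{proof}

The singular members of $|L|$ form the dual variety of $X$. When this is a hypersurface, its degree is the number of critical points of a Lefschetz pencil. For $L=\mathcal O(1,\ldots,1)$ its equation is the hyperdeterminant \cite[Chapter 14]{GKZ}.

\begin{corollary}
For every format in which the hyperdeterminant exists, there are real tensors $T_0,T_1$ such that $\operatorname{Det}(\lambda T_0+\mu T_1)$ is a product of pairwise nonproportional real linear forms.
\end{corollary}

\begin{example}
Let us follow the count for plane curves of degree $d$. Only the final systems on the points $\{x_0=x_1=0\}$, $\{x_0=y_0=0\}$ and $\{y_0=y_1=0\}$ contribute. Each contributes $1$ if none of its exponents is zero, and $0$ otherwise.

The first round gives, for $0\leq j<d$, a system on the line $\{x_0=0\}$ with labels $f_j,f_{j+1}$ of degrees $d-j$, $d-j-1$ and exponents $j+1$, $-j$. In the second round, cutting $f_{j+1}$ gives $d-j-1$ systems without zero exponents. Cutting $f_j$ gives $d-j-1$ such systems if $j\geq1$ and none if $j=0$. So the point $\{x_0=x_1=0\}$ contributes $\binom d2+\binom{d-1}2=(d-1)^2$. By symmetry, so does $\{y_0=y_1=0\}$. At $\{x_0=y_0=0\}$ we choose one of $d-1$ layers for $f$ and one of $d-1$ layers for $g$. The total is $3(d-1)^2$.
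\end{example}

\section{The Real $A$-Discriminant}\label{sec:toric}

Let $P\subset\R^n$ be a full-dimensional lattice polytope whose toric variety $X$ is smooth, and let $L_P$ be the corresponding very ample bundle. Now the varieties $S^\circ$ cut out by flags have nonzero Euler characteristic, and we have to produce their critical points. Patchworking does this for generic monomials. So we first cut along the toric boundary, in order to introduce a generic monomial factor.

By \cite[Chapter III]{KKMS}, there is an integer $c_0\geq1$ such that $Q=c_0P$ has a regular unimodular triangulation. We fix one and put $H=c_0L_P$. For each ray $\rho$ of the fan let $D_\rho$ be the toric divisor. We identify a cone $\gamma$ with its set of rays, and write $F_\gamma$ and $O_\gamma$ for the corresponding face of $Q$ and torus orbit. The volume of a face is normalized so that a unimodular simplex has volume one.

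Let $\Lambda$ be the group of integer vectors $s=(s_\rho)$ such that $\sum s_\rho D_\rho\sim\kappa H$ for some $\kappa\in\Z$. Such a vector is the divisor of a unique monomial $x^m$, regarded as a rational section of $\kappa H$. The pair $(m,\kappa)$ identifies $\Lambda$ with $\Z^{n+1}$. The subgroup
\[\Lambda_\gamma=\{s\in\Lambda\ |\ s_\rho=0\text{ for }\rho\in\gamma\}\]
consists of the lattice points in the linear span of $F_\gamma\times\{1\}$. If $v_0,\ldots,v_q$ are the vertices of a maximal simplex of the triangulation of $F_\gamma$, then the vectors $(v_k,1)$ are a basis of $\Lambda_\gamma$.

\begin{definition}
An element of $\Lambda_\gamma$ is \textbf{generic} if, in each of these bases, no nonempty set of its coordinates has sum zero.
\end{definition}

\begin{proposition}\label{prop:patch}
Let finitely many cones $\gamma$ and generic elements $(m,\kappa)\in\Lambda_\gamma$ be given. There is a flag $\sigma_0,\ldots,\sigma_n$ of $H$, whose divisors form a transversal family with the $D_\rho$, with the following property. For each given element and each $0\leq l\leq q=\dim F_\gamma$, the function $x^m/\sigma_l^\kappa$ has at least $\binom ql\Vol(F_\gamma)$ nondegenerate real critical points on
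\[O_\gamma\cap\{\sigma_0=\cdots=\sigma_{l-1}=0,\ \sigma_l\neq0\}.\]
\end{proposition}
\begin{proof}
Let $\mu:Q\cap\Z^n\rightarrow\Z$ induce the triangulation and let $\iota:Q\cap\Z^n\rightarrow\Z$ be injective. For a large integer $C$ put
\[\eta(v,i)=C\mu(v)-i\,\iota(v),\qquad\sigma_i=\sum_{v\in Q\cap\Z^n}t^{\eta(v,i)}x^v.\]
We look for critical points of
\begin{equation}\label{eq:cayley}
\sum_{i=0}^l\lambda_i\sigma_i+\log(x^m\lambda_l^\kappa),\qquad x\in O_\gamma,\quad\lambda_i\neq0.
\end{equation}
This is a function on a torus of dimension $q+l+1$, whose characters are the monomials $x^{m'}\prod\lambda_i^{k_i}$ with $(m',\sum k_i)\in\Lambda_\gamma$. The monomials $\lambda_ix^v$ in \eqref{eq:cayley} are the lattice points of $F_\gamma\times\Delta_l$, where $\Delta_l$ is the standard simplex.

The function $\mu$ subdivides this polytope into the cells $\tau\times\Delta_l$, with $\tau$ a maximal simplex of $F_\gamma$. For large $C$, the function $\eta$ refines each cell by its staircase triangulation \cite[Section 6.2]{DRS}. That is, if $v_0,\ldots,v_q$ are the vertices of $\tau$ ordered by $\iota$, there is one maximal simplex
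\[\{\lambda_ix^{v_k}\ |\ 0\leq i\leq l,\ p_i\leq k\leq p_{i+1}\}\]
for each sequence $0=p_0\leq p_1\leq\cdots\leq p_{l+1}=q$. We only use the sequences with $p_0<p_1<\cdots<p_l$. They give $\binom ql\Vol(F_\gamma)$ simplices.

The monomials of such a simplex are the edges of a spanning tree of the complete bipartite graph on $v_0,\ldots,v_q$ and $\lambda_0,\ldots,\lambda_l$. Hence they are a basis of the character lattice. Let $\beta_1,\ldots,\beta_{q+l+1}$ be the coordinates of $x^m\lambda_l^\kappa$ in this basis. To compute $\beta_j$, delete the $j$-th edge and take the component of the tree that does not contain $\lambda_l$. Then $\pm\beta_j$ is the sum of the coordinates of $(m,\kappa)$ at the vertices $v_k$ of this component. There is at least one such vertex, because $\lambda_i$ is not a leaf for $i<l$. By genericity, $\beta_j\neq0$.

Take as coordinates $y_j$ the terms $t^{\eta(v,i)}\lambda_ix^v$ of the simplex. Up to an additive constant, \eqref{eq:cayley} becomes
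\[\sum_j(y_j+\beta_j\log y_j)+O(t).\]
For small $t>0$ it has a nondegenerate real critical point near $y_j=-\beta_j$. Different simplices give points with different orders of magnitude in $t$, so these points are distinct.

Fix a value of $t$ that works for all the given data. By Bertini's theorem, after a small real perturbation the $\sigma_i$ have no common zero and their divisors form a transversal family with the $D_\rho$. The critical points persist, and they give distinct nondegenerate real critical points of $x^m/\sigma_l^\kappa$ on the stated variety.
\end{proof}

A toric divisor may be rigid, so it need not belong to a flag. Instead we move it with the help of $H$, at the price of cutting along the same divisor several times.

\begin{definition}
Fix $K$ such that every $D_\rho+KH$ is base point free. A \textbf{word} is a sequence $\omega=(\rho_1,\ldots,\rho_l)$ of $l\geq1$ distinct rays such that $\{\rho_1,\ldots,\rho_{l-1}\}$ is a cone. A \textbf{boundary schedule} has one round for each word, with shorter words first, and $D_{(\omega)}=D_{\rho_l}$. If $\{\rho_1,\ldots,\rho_l\}$ is not a cone, we put $\psi_\omega=0$. If it is a cone, some monomial section of $D_{\rho_l}+KH$ does not vanish on its orbit. This gives a relation
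\begin{equation}\label{eq:move}
D_{\rho_l}+KH\sim\sum_{\rho\notin\omega}\psi_{\omega,\rho}D_\rho,\qquad\psi_{\omega,\rho}\geq0,
\end{equation}
and we put $\psi_\omega=\sum_{\rho\notin\omega}\psi_{\omega,\rho}\,\e_{(\rho_1,\ldots,\rho_l,\rho)}$.
\end{definition}

We regard a vector indexed by the rays as a weight supported on the words of length one. We can now prove the main result.

\begin{theorem}\label{thm:toric}
Let $P$ be a smooth lattice polytope. There is an integer $d_0$ such that, for all $0\leq r<n$ and $d,d_1,\ldots,d_r\geq d_0$, the set of pencil systems of $(dL_P;d_1L_P,\ldots,d_rL_P)$ is solvable. In particular, this tuple is totally real.
\end{theorem}
\begin{proof}
We run a boundary schedule and then a flag schedule.

\emph{Step 1: a generic total weight.} Suppose that a system with $S=X$ and $E=0$ has total weight $w$, supported on the words of length one. By \eqref{eq:total}, the divisor of a final descendant under the boundary schedule has coefficients $T(w)$, where $T$ is a linear map that depends only on the sequence of types (A), (B), (C). This sequence also determines the cone $\gamma$ given by the final set $J$. So there are finitely many pairs $(\gamma,T)$, independently of $w$ and of the labels.

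The map $T$ fixes every vector that vanishes on $\gamma$. Indeed, the divisors in the rounds of types (A) and (C) belong to $\gamma$. For such a vector, $w_k$ and $s$ are zero in these rounds by induction, and \eqref{eq:total} only moves each coordinate $w_\rho$ to $s_\rho$. In particular, $T$ is the identity on $\Lambda_\gamma$.

Genericity in $\Lambda_\gamma$ means that finitely many nonzero linear forms $\ell$ do not vanish. Extend them linearly to all vectors indexed by the rays. By the previous paragraph, no form $\ell\circ T$ is identically zero on $\Lambda$. The conditions $w_\rho>0$ define the interior of the cone over $Q\times\{1\}$. So we can fix $w\in\Lambda$ with all $w_\rho>0$ and all $\ell(T(w))\neq0$.

\emph{Step 2: the boundary schedule.} Write $L_P\sim\sum\zeta_\rho D_\rho$ with $\zeta_\rho\geq0$, and use the order of Definition~\ref{def:pencil}. If a label has bundle $d'L_P$, let $j$ be the remainder of $d'$ modulo $c_0$. Give it the weight $j\zeta+w$ if it is $f$ or $f'$, and the weight $j\zeta$ otherwise. In both pencil systems every partial sum is at least $w$, and the total weight is $w$. So they are positive. By Theorem~\ref{thm:reduction}, it is enough to prove that the set $\mathcal S$ of their final descendants is solvable.

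We need the bundles of the labels in $\mathcal S$. Say that a word occurs in a system if some label of the system has nonzero weight at that word. If $(\rho_1,\ldots,\rho_l)$ occurs in a descendant, then $\rho_1,\ldots,\rho_{l-1}\in J$. This follows by induction, since for $l\geq2$ this word can only start to occur in the round of $(\rho_1,\ldots,\rho_{l-1})$, in type (A) or (C), and from a system in which the shorter word occurs. Hence, if a word that is not a cone occurs in a system at the start of its round, then its divisor does not meet $S$ and only type (B) is possible.

Each initial label satisfies
\[L_b\sim\sum_\omega\a_{b,\omega}D_{(\omega)}+k_bH\]
for an integer $k_b$, which tends to infinity with its degree. By \eqref{eq:layers}, \eqref{eq:move} and the previous paragraph, the same relation holds for every label that occurs in a descendant, with $k_{b_j}=k_b-(m_b-j)K$.

The weights, exponents and divisors of all descendants depend only on $r$ and on the remainders of the degrees modulo $c_0$. So every label $b$ that occurs in $\mathcal S$ has $L_b\sim k_bH$, where $k_b$ differs from the number $k$ of its initial label by an amount that is bounded independently of the degrees. The exponents and the number of labels are bounded in the same way. For large $d_0$ all these $k_b$ are positive.

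A system in $\mathcal S$ has $S=\overline{O}_\gamma$ and $E=\sum_{\rho\notin\gamma}s_\rho D_\rho$, with $s=T(w)$. Here $s_\rho\geq w_\rho>0$ for $\rho\notin\gamma$, by \eqref{eq:total} and positivity. Definition~\ref{def:system} gives
\begin{equation}\label{eq:kappa}
E\sim\kappa H,\qquad\text{where }\kappa=-\sum_{b\in I}a_bk_b.
\end{equation}
Since $E$ is effective and nonzero, $\kappa>0$. Moreover $s\in\Lambda_\gamma$, and $s$ is generic by Step 1.

\emph{Step 3: the flag schedule.} Let $\sigma_0,\ldots,\sigma_n$ be the flag given by Proposition~\ref{prop:patch} for these finitely many pairs $(\gamma,s)$. We run its flag schedule on $\mathcal S$, with the order of the labels \emph{reversed}. A label that occurs in $\mathcal S$ gets the weight $k_b$ at $\sigma_0$, and the others get weight zero. We claim that every system in $\mathcal S$ is negative for this schedule. By \eqref{eq:kappa}, it is enough to prove that, in the old order,
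\begin{equation}\label{eq:W}
\sum_{b\in I,\ b\leq c}a_bk_b>0\qquad\text{for every }c\in I\text{ except the last one.}
\end{equation}

The labels of the system that come from one initial label form an interval of $I$, which we call a block. An inner child replaces an exponent by two consecutive exponents with the same sum, and we saw in the proof of Theorem~\ref{thm:reduction} that the first of them is positive. By induction, the exponents of a block add up to the exponent of its initial label, and every proper nonempty initial segment of a block has positive sum. The sums of the blocks are $1,0,\ldots,0,-1$, and the first block comes from $f$ or $f'$. So, if we replace each $k_b$ by the number $k$ of its initial label, the sum in \eqref{eq:W} is at least $k_f=k_{f'}$. This replacement changes the sum by a bounded amount. Therefore \eqref{eq:W} holds for large $d_0$.

\emph{Step 4: the final systems.} By Lemma~\ref{lem:flag}, the final descendants of $\mathcal S$ have labels with trivial bundles and
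\[S=\overline{O}_\gamma\cap\{\sigma_0=\cdots=\sigma_{l-1}=0\},\qquad\varphi=x^m/\sigma_l^\kappa,\]
where $(m,\kappa)$ corresponds to $s$ and $l\leq q=\dim F_\gamma$. We have $c(\Omega_X)=\prod_\rho(1-D_\rho)$, and $s_\rho\neq0$ for all $\rho\notin\gamma$. By adjunction, the number \eqref{eq:PH} is
\[\int_{\overline{O}_\gamma}\frac{H^l}{(1-H)^{l+1}}=\binom ql\int_{\overline{O}_\gamma}H^q=\binom ql\Vol(F_\gamma).\]
By Proposition~\ref{prop:patch} and Example~\ref{ex:trivial}, these systems are solvable. By Theorem~\ref{thm:reduction}, so is $\mathcal S$.
\end{proof}

For $A=dP\cap\Z^n$, the singular members of $|dL_P|$ are the zeros of the $A$-discriminant. Its degree is given by the formula of \cite[Chapter 9]{GKZ}, so Lemma~\ref{lem:pencil} yields an exact real count.

\begin{corollary}\label{cor:count}
Let $P$ be a smooth lattice polytope of dimension $n\geq2$, let $d$ be large enough and let $A=dP\cap\Z^n$. There is a nonempty open set of configurations of $|A|-2$ points in $(\R^*)^n$ such that all the
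\[\sum_{F\text{ face of }P}(-1)^{n-\dim F}(\dim F+1)\Vol(F)\,d^{\dim F}\]
singular hypersurfaces with support $A$ through the points are real, each of them with one real node. The pencil through the points is a real line on which all roots of the $A$-discriminant are real and simple.
\end{corollary}

\begin{example}
For projective space, Theorem~\ref{thm:products} removes the condition on the degree. For all $n,d\geq2$ there are configurations of $\binom{n+d}{n}-2$ real points of $\PP^n$ through which all $(n+1)(d-1)^n$ singular hypersurfaces of degree $d$ are real. In particular, the largest number of real singular surfaces in a generic real pencil of degree $d$ in $\PP^3$ is $4(d-1)^3$.
\end{example}

\end{document}
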